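\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\def\phi{\varphi}

\begin{document}

\title{Nonlinear boundary conditions and the stability of periodic solutions of Hamiltonian systems with finitely many orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonlinear boundary conditions are used as a test for the stability of periodic solutions of Hamiltonian systems. On a closed monotone symplectic manifold, a single contractible periodic orbit that is not formally conjugate to a rotation is shown to force a polynomial lower bound on the spectral norm of all iterates. It follows that if a Hamiltonian diffeomorphism of $\CP^n$ has finitely many periodic points and a Liouville rotation vector, then every periodic point is linearly stable and formally linearizable. If the map is also real analytic, it has exactly $n+1$ periodic points, as the Hofer--Zehnder conjecture predicts. The dimension is arbitrary, and neither non-degeneracy nor non-resonance is assumed.
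\end{abstract}

\section{Introduction}

A Hamiltonian system with only finitely many periodic solutions is expected to resemble a system of harmonic oscillators: the number of these solutions should be minimal, and each should be elliptic. For convex energy surfaces, see \cite{LZ} and the recent account in \cite{CGG3}. We study the time-periodic form of the problem, which concerns a Hamiltonian diffeomorphism $\phi$ of $\CP^n$ with finitely many periodic points. The two questions are:
\begin{itemize}
\item Is every periodic point of $\phi$ elliptic?
\item Does $\phi$ have exactly $n+1$ periodic points? This is the Hofer--Zehnder conjecture.
\end{itemize}
Shelukhin \cite{Sh} answered the second question when points are counted by the dimension of their local Floer homology. His theorem gives no information on degenerate points whose local homology vanishes. For the first question, Ginzburg and G\"urel \cite{GG4} proved ellipticity in arbitrary dimension for maps with exactly $n+1$ periodic points, under a non-resonance condition. For such maps they also proved $C^0$-rigidity, which excludes unstable manifolds, when the rotation vector has exponentially good rational approximations \cite{GG3}. This extended a theorem of Bramham \cite{Br}.

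We answer the first question for all Liouville rotation vectors, and the second for all Liouville rotation vectors when $\phi$ is real analytic. Resonances and homologically trivial points are allowed.

Ghoussoub and Moameni \cite{GM} solved convex Hamiltonian systems under a large class of nonlinear boundary conditions by treating the boundary condition as a free term in the functional. We borrow this point of view, though not their selfdual method. We look at problems of the form
\begin{equation}\label{bvp}
\dot u(t)=X_H(t,u(t))\quad\hbox{on } [0,k],\qquad u(0)=g\big(u(k)\big),
\end{equation}
where $g$ is a Hamiltonian diffeomorphism of our choice. If $\phi^k$ is close to the identity in the spectral norm, then (\ref{bvp}) has almost the same Floer theory as the equation $z=g(z)$. We show that an unstable orbit is incompatible with this for a suitable $g$.

Let $(M^{2n},\omega)$ be a closed connected monotone symplectic manifold, that is, $[\omega]=\lambda c_1$ on $\pi_2(M)$ for some $\lambda>0$. All maps are of class $C^\infty$, and homology has coefficients in $\Z_2$. The spectral norm of a Hamiltonian diffeomorphism $\psi$ is
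\[
\gamma(\psi)=\inf\big\{c([M],F)+c([M],\bar F)\big\}.
\]
Here $F$ runs over the Hamiltonians generating $\psi$, $\bar F$ generates the inverse flow, and $c$ is the Floer min-max value. The norm $\gamma$ is subadditive, vanishes only at the identity, and is bounded above by the Hofer norm.

\begin{definition}\rm
Let $x$ be a periodic point of $\phi$ of period $q$. Its {\it multipliers} are the eigenvalues of $D\phi^q(x)$. It is {\it elliptic} if they all have modulus one. It is {\it formally a rotation} if a formal change of coordinates turns the Taylor series of $\phi^q$ at $x$ into a direct sum of planar linear rotations.
\end{definition}

Our first result holds without any assumption on the number of periodic points.

\begin{theorem}\label{main1}
Let $\phi$ be a Hamiltonian diffeomorphism of $M$, and let $x$ be a periodic point with contractible orbit. Let $2m$ be the number of its multipliers on the unit circle, counted with multiplicity.
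\begin{description}
\item[(1)] If $m<n$, there is $c>0$ such that
\[
\gamma(\phi^k)\ge c\,k^{-16m^2}\quad\hbox{for all } k\ge1.
\]
\item[(2)] If $m=n$ and $x$ is not formally a rotation, there are $c,N>0$ such that $\gamma(\phi^k)\ge c\,k^{-N}$ for all $k\geq1$.
\end{description}
\end{theorem}

For $m=0$, this says that one hyperbolic orbit keeps all iterates a definite distance from the identity. \c{C}ineli, Ginzburg and G\"urel \cite{CGG2} obtained that conclusion from more than $\dim H_*(M)$ hyperbolic points. The main case is $0<m<n$. There $x$ need not be isolated as an invariant set, so the crossing energy theorem of \cite{GG2,GG3} is unavailable. Moreover $D\phi^k$ grows exponentially, so estimates through the Lipschitz constant, as in \cite{JS}, give only exponentially small bounds.

Now let $M=\CP^n$, with lines of area one, and suppose that $\phi$ has finitely many periodic points. Choose $q$ such that $\psi=\phi^q$ fixes all of them and such that every multiplier of $\psi$ which is a root of unity equals $1$. Call a fixed point of $\psi$ {\it essential} if its local Floer homology is non-zero. There are at most $n+1$ essential points by \cite{Sh}. Their actions $\A(x)$ are defined modulo $\Z$ and a common constant. We set
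\[
\theta=\big(\A(x)-\A(y)\big)_{x,y\ \rm essential},\qquad
\|k\theta\|=\max_{x,y}\ {\rm dist}\big(k(\A(x)-\A(y)),\Z\big).
\]
For a unitary map, the entries of the {\it rotation vector} $\theta$ are the rotation angles of $\psi$ divided by $2\pi$.

\begin{theorem}\label{main2}
Let $\phi$ be a Hamiltonian diffeomorphism of $\CP^n$ such that:
\begin{description}
\item[($B_1$)] $\phi$ has finitely many periodic points.
\item[($B_2$)] $\theta$ is Liouville, that is, $\liminf_{k\to\infty}k^N\|k\theta\|=0$ for every $N$.
\end{description}
\noindent (1) Every periodic point of $\phi$ is formally a rotation. In particular, it is elliptic and its linearization is diagonalizable over $\C$.

\noindent (2) If $\phi$ is real analytic, then it has exactly $n+1$ periodic points. They are fixed points, and none of their multipliers is a root of unity.
\end{theorem}

Condition $(B_2)$ involves only the essential points, whereas the conclusions concern all periodic points. For ellipticity alone, it is enough that $(B_2)$ hold for the single exponent $N=16(n-1)^2$. We do not settle the two questions in full. The method does not reach Diophantine vectors of small exponent, and in the $C^\infty$ category it does not exclude additional, infinitely degenerate, periodic points.

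In Section 2 we study (\ref{bvp}) near an unstable orbit and prove part (1) of Theorem \ref{main1}. Section 3 contains the remaining proofs and an application to convex Hamiltonians.

\section{Unstable orbits and general boundary conditions}

\subsection{Floer homology with a boundary Hamiltonian}

If $F$ and $G$ are Hamiltonians, we write $F\#G$ for their concatenation in time, with $F$ acting first. When $F$ generates $\phi^k$ and $G$ generates $g$, the closed orbits of $F\#G$ correspond to the solutions of (\ref{bvp}).

The Floer complex of a non-degenerate Hamiltonian $K$ is generated by capped closed orbits $\bar z$. It is graded by the Conley--Zehnder index $\mu$ and filtered by the action
\[
\A_K(\bar z)=\int K(t,z(t))\,dt-\int_{\bar z}\omega .
\]
If $Q$ is the linearized return map of $z$, then
\begin{equation}\label{parity}
(-1)^{\mu(\bar z)-n}={\rm sign}\det(I-Q).
\end{equation}
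By monotonicity, the complex is finite dimensional in each degree. It is therefore a filtered direct sum of complexes with one generator, or with two generators $v,w$ such that $\partial v=w$. These summands are the bars of its barcode. The left endpoint of a bar of degree $j$, and the finite right endpoint of a bar of degree $j-1$, are actions of capped orbits of index $j$.

We use the following result of Kislev and Shelukhin \cite{KS}.

\begin{proposition}\label{KSprop}
Let $F$ generate $\psi$, and let $\delta>\gamma(\psi)$. There are a real number $s$ and an even integer $d$ with the following property. For every $G$, the graded barcode of $F\#G$, shifted by $-s$ in action and by $-d$ in degree, is at bottleneck distance less than $\delta$ from that of $G$.
\end{proposition}

It matters for us that $s$ and $d$ do not depend on $G$. The interleaving in \cite{KS} is multiplication by cycles representing $[M]$ for $F$ and $\bar F$, so its shifts depend only on $F$. To approach the infimum defining $\gamma$, one changes $F$ by a Hamiltonian loop. This shifts all actions by a constant and all indices by an even integer \cite{Se}. Barcodes of degenerate Hamiltonians are defined by continuity in the Hofer norm.

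Say that a capped orbit is {\it $E$-isolated} if every Floer cylinder of positive energy that starts or ends at it has energy greater than $E$. That such orbits produce long bars was observed in \cite{CGG1}. We need to keep track of the action and the index as well.

\begin{lemma}\label{match}
Let $F$ generate $\psi$, let $\eps>2\gamma(\psi)$, and let $s$ be given by Proposition \ref{KSprop} with $\delta=\eps/2$. Let $G$ be non-degenerate, and let $K$ be a non-degenerate Hamiltonian sufficiently close to $F\#G$. If $\bar x$ is a $2\eps$-isolated capped orbit of $K$, then $G$ has a capped orbit $\bar y$ such that
\[
\mu(\bar y)\equiv\mu(\bar x)\pmod 2,\qquad |\A_G(\bar y)+s-\A_K(\bar x)|\le2\eps .
\]
\end{lemma}

\paragraph{Proof:} Put $a=\A_K(\bar x)$, and consider the action windows $I=[a-2\eps,a+\eps)$ and $I'=I+\eps$. In the complex of either window, $\bar x$ is a cycle and occurs in no boundary. Hence the natural map $HF^I(K)\to HF^{I'}(K)$ is non-zero in degree $\mu(\bar x)$.

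The same must hold for one summand of the decomposition above. This summand has a generator of degree $\mu(\bar x)$ with action in $I\cap I'$, and its other generator, if there is one, has action outside $I\cup I'$. The corresponding bar is longer than $\eps$ and has an endpoint within $\eps$ of $a$. The shifted barcode of $K$ is at distance less than $\eps/2$ from that of $G$, so this bar is matched with a bar of $G$. The corresponding endpoint of the latter is the action of the required $\bar y$. $\square$

\subsection{The choice of the boundary condition}

The next lemma provides the linear part of $g$. It reverses the sign in (\ref{parity}), while the inverse of the linearized problem remains of polynomial size. From here on, $c$ and $C$ denote positive constants that do not depend on $k$.

\begin{lemma}\label{linear}
Let $P\in Sp(2n)$ have exactly $2m<2n$ eigenvalues on the unit circle. There is a finite set ${\cal L}\subset Sp(2n)$ such that, for each large $k$, some $L\in{\cal L}$ has the following properties.
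\begin{enumerate}
\item $\det(I-L)>0$ and $\det(I-LP^k)<0$.
\item If $\xi_{j+1}=P\xi_j+f_j$ for $0\le j<k$ and $\xi_0=L\xi_k+f_k$, then
\[
\|\xi\|_{\ell^2}\le Ck^{4m^2}\|f\|_{\ell^2}.
\]
\end{enumerate}
\end{lemma}

\paragraph{Proof:} Split $\R^{2n}$ symplectically into the central space $E^c$ and the hyperbolic space $E^u\oplus E^s$ of $P$. We take $L=L_c\oplus L_h$ and treat the two parts separately.

\smallskip
\noindent{\it The central part.} Suppose that $m>0$, and identify $E^c$ with $\R^{2m}$ with its standard complex structure $J$. Put $Q=P^k|_{E^c}$. Write $Q$ in blocks with respect to the eigenspaces of $J$ in $\C^{2m}$. For $z=e^{i\alpha}$ we have
\[
D(z):=\det(I-e^{\alpha J}Q)=
\det\begin{pmatrix}z^{-1}I-Q_{++}&-Q_{+-}\\-Q_{-+}&zI-Q_{--}\end{pmatrix}.
\]
This is a Laurent polynomial with exponents between $-m$ and $m$, and the coefficient of $z^m$ is $\det(-Q_{++})$. Since $Q$ is symplectic,
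\[
Q_{++}^*Q_{++}=I+Q_{-+}^*Q_{-+},
\]
so this coefficient has modulus at least one. It is also the mean of $z^{-m}D(z)$ over the angles
\[
\alpha_l=\frac{(2l+1)\pi}{2m+1},\qquad 0\le l\le2m.
\]
We may thus choose $L_c=e^{\alpha_lJ}$ with $|\det(I-L_cQ)|\ge1$. Since $\alpha_l\notin2\pi\Z$, we also have $\det(I-L_c)>0$.

On $E^c$ we have $\|P^j\|\le Ck^{2m-1}$ for $0\le j\le k$. Cramer's rule gives $\|(I-L_cQ)^{-1}\|\le Ck^{(2m-1)^2}$. The central components satisfy
\[
(I-L_cQ)\xi^c_0=f^c_k+L_c\sum_{i<k}P^{k-1-i}f^c_i,\qquad
\xi^c_j=P^j\xi^c_0+\sum_{i<j}P^{j-1-i}f^c_i .
\]
Since $(2m-1)^2+2(2m-1)=4m^2-1$, we get $\max_j|\xi_j^c|\le Ck^{4m^2-1}\sum_i|f_i^c|$. Passing to $\ell^2$ norms costs one more factor $Ck$.

\smallskip
\noindent{\it The hyperbolic part.} Choose a symplectic basis $(u_i,s_i)$ with $u_i\in E^u$ and $s_i\in E^s$. In this basis $P$ restricts to $P_h={\rm diag}(U,S)$, where $U^{-j}$ and $S^j$ tend to zero exponentially. Let $L_h^+$ and $L_h^-$ be the rotations by $\pi/3$ and $2\pi/3$ in the plane of $u_1,s_1$, extended by $-I$ on the other planes. Then $\det(I-L_h^\pm)>0$, and the $E^u\to E^u$ blocks are
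\[
L^\pm_{uu}={\rm diag}(\pm\tfrac12,-1,\dots,-1).
\]
As $k\to\infty$,
\[
\frac{\det(I-L_h^\pm P_h^k)}{\det U^k}
=\det\big({\rm diag}(U^{-k},I)-L_h^\pm\,{\rm diag}(I,S^k)\big)
\longrightarrow\det(-L_{uu}^\pm).
\]
The two limits have opposite signs. For large $k$, one of the matrices $L=L_c\oplus L_h^\pm$ therefore satisfies the first assertion.

It remains to estimate the hyperbolic components, for either choice. We solve forwards on $E^s$ and backwards on $E^u$:
\[
\xi_j^s=S^j\xi_0^s+\sum_{i<j}S^{j-1-i}f_i^s,\qquad
\xi_j^u=U^{j-k}\xi_k^u-\sum_{j\le i<k}U^{j-1-i}f_i^u .
\]
By Young's inequality, the $\ell^2$ norm of $\xi^s+\xi^u$ is at most $C(|\xi_0^s|+|\xi_k^u|+\|f\|_{\ell^2})$. Inserting these formulas in the boundary condition gives
\[
|\xi_0^s-L_h\xi_k^u|\le C\|f\|_{\ell^2}+Ce^{-ck}\big(|\xi_0^s|+|\xi_k^u|\big).
\]
The map $(a,b)\mapsto a-L_hb$ is injective on $E^s\times E^u$, because $L_{uu}$ is invertible. Hence $|\xi_0^s|+|\xi_k^u|\le C\|f\|_{\ell^2}$ for large $k$. $\square$

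\subsection{An energy estimate on long time intervals}

Fix $x\in M$, a Darboux chart centred at $x$, and a compatible almost complex structure $J_0$. Floer cylinders are the finite energy solutions of
\[
\partial_su+J_t(u)\big(\partial_tu-X_K(t,u)\big)=0,\qquad u:\R\times\R/T\Z\to M,
\]
where $J_t$ is a regular family that is $C^\infty$-close to $J_0$. We use the following standard consequence of the mean value inequality (see \cite{Sa,GG3}). Given a bound on the $C^4$ norm of $K$, there is $\eps_0>0$, independent of $T\ge1$, such that $|\partial_su|\le1$ everywhere whenever the energy $E(u)=\iint|\partial_su|^2$ is less than $\eps_0$.

\begin{proposition}\label{energy}
Let $K$ be a non-degenerate $T$-periodic Hamiltonian, $T\geq1$, for which $x$ is a constant orbit. Put $B(t)=DX_K(t,x)$, and assume that for some $\Lambda\ge1$
\begin{equation}\label{green}
\|\xi\|_{L^2}\le\Lambda\|\dot\xi-B(t)\xi\|_{L^2}
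\quad\hbox{for all }\xi\in H^1(\R/T\Z;\R^{2n}).
\end{equation}
Then $x$, with any capping, is $c\Lambda^{-4}$-isolated. The constant $c$ depends on $K$ only through a bound on its $C^4$ norm, and it is independent of $T$.
\end{proposition}

\paragraph{Proof:} Let $u$ be a Floer cylinder of positive energy with one end at $x$. We may assume that $E(u)<\eps_0$. The Floer equation then gives $|\partial_tu|\le C$.

Let $r_0$ be the radius of a closed ball in the chart. Let $\rho$ be the function equal to $|z|$ on that ball and to $r_0$ on the rest of $M$. Put
\[
h(s)=\|\rho(u(s,\cdot))\|_{L^2(\R/T\Z)}.
\]
Since $\rho(u(s,t))$ is bounded and uniformly Lipschitz in $t$, and $\rho$ is Lipschitz, we have
\begin{equation}\label{interp}
\max_t\rho(u(s,t))^3\le Ch(s)^2,\qquad
|h'(s)|\le C\|\partial_su(s,\cdot)\|_{L^2}\quad\hbox{a.e.}
\end{equation}
In the chart, $|X_K(t,z)-B(t)z|\le C_1|z|^2$. Put $r=c_1/\Lambda$, where $0<c_1<\min\{r_0,1/(2C_1)\}$. By (\ref{green}), every loop $z$ with $\max|z|\le r$ satisfies
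\begin{equation}\label{slope}
\|\dot z-X_K(t,z)\|_{L^2}\ge\Big(\frac1\Lambda-C_1r\Big)\|z\|_{L^2}\ge\frac1{2\Lambda}\|z\|_{L^2}.
\end{equation}
By (\ref{interp}), this applies to $z=u(s,\cdot)$ whenever $h(s)\le h_0:=c_2r^{3/2}$, with $c_2$ a small constant. For such $s$, the Floer equation yields
\[
\|\partial_su(s,\cdot)\|_{L^2}\ge\frac{c\,h(s)}\Lambda .
\]

Suppose that $h(s)\le h_0$ for all $s$. Then $u$ stays in the ball of radius $r$, and by (\ref{slope}) its other end is also $x$. The two cappings agree, so $E(u)=0$, a contradiction. Hence there is a half-line $I$ on which $h\le h_0$, such that $h\to0$ at its infinite end and $h=h_0$ at its finite end. Therefore
\[
E(u)\ge\int_I\|\partial_su\|_{L^2}^2\,ds
\ge\frac c\Lambda\int_Ih|h'|\,ds
\ge\frac{c\,h_0^2}{2\Lambda}\ge c'\Lambda^{-4}.
\qquad\square
\]

\paragraph{Proof of Theorem \ref{main1}, Part (1):}
Since $\gamma(\phi^{qk})\le q\gamma(\phi^k)$, we may assume that $x$ is a fixed point. Its orbit is contractible. After composing the flow with a Hamiltonian loop (see \cite{Gi}), we may assume that $\phi$ is generated by a $1$-periodic $H$ for which $x$ is a constant orbit. We may also assume that $H$ vanishes near integer times. Put $P=D\phi(x)$.

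\smallskip
\noindent{\it Step 1: a family of boundary conditions.}
For each $L$ in the finite set ${\cal L}$ of Lemma \ref{linear}, choose a non-degenerate Hamiltonian $G$, supported in $0<t<1/2$, such that $x$ is a constant orbit and the time-one map $g$ satisfies $Dg(x)=L$. To obtain it, cut off a quadratic Hamiltonian generating $L$ and perturb away from $x$. This is possible because $\det(I-L)\ne0$.

Let $\chi$ be a function equal to $1$ near $x$ whose support contains no other fixed point of $g$. Let $\beta$ be supported in $(1/2,1)$ with integral one. Define
\[
G_\tau(t,z)=G(t,z)+\tau\beta(t)\chi(z).
\]
The map $g$ has no fixed point in the compact support of $d\chi$. Hence there is $\tau_0>0$ such that, for $0\le\tau\le\tau_0$, the Hamiltonian $G_\tau$ has the same closed orbits as $G$, with the same linearizations. The action of $x$ increases by $\tau$, and all other actions are unchanged.

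Let ${\cal S}$ be the set of actions of those capped orbits of $G$ whose underlying orbit is not $x$. It is a finite union of cosets of the discrete group $\omega(\pi_2(M))$. So there is $\nu\ge1$ such that no interval of length $\tau_0+4$ contains more than $\nu$ points of ${\cal S}$. We can use the same $\tau_0$ and $\nu$ for all $L\in{\cal L}$.

\smallskip
\noindent{\it Step 2: the orbit $x$ is isolated.}
Let $k$ be large, and choose $L$ by Lemma \ref{linear}. Let $F$ be $H$ on $[0,k]$, and regard $F\#G_\tau$ as a Hamiltonian of period $k+1$. Its $C^4$ norm is bounded independently of $k$ and $\tau$. The linearized return map at $x$ is $LP^k$, so $x$ is non-degenerate. Let $K_\tau$ be an arbitrarily small non-degenerate perturbation of $F\#G_\tau$ that agrees with it near $x$.

Let $\xi$ be $(k+1)$-periodic and put $f=\dot\xi-B(t)\xi$. The values $\xi_j=\xi(j)$ satisfy the system in Lemma \ref{linear}, with
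\[
|f_j|\le C\|f\|_{L^2(j,j+1)},\qquad
\|\xi\|_{L^2(j,j+1)}\le C\big(|\xi_j|+\|f\|_{L^2(j,j+1)}\big).
\]
Thus (\ref{green}) holds with $\Lambda=Ck^{4m^2}$. By Proposition \ref{energy}, the orbit $x$ with its constant capping $\bar x$ is $2\eps$-isolated for $K_\tau$, where
\[
\eps=c_0k^{-16m^2}.
\]
Here $c_0>0$ is independent of $k$ and $\tau$, and we take $c_0<\min\{1,\tau_0/(4\nu)\}$.

\smallskip
\noindent{\it Step 3: varying the action.}
Suppose that $\gamma(\phi^k)<\eps/2$. We have $\A_{K_\tau}(\bar x)=a+\tau$, with $a$ independent of $\tau$. Lemma \ref{match} gives a number $s$, also independent of $\tau$, and for each $\tau$ a capped orbit $\bar y_\tau$ of $G_\tau$ with
\[
\mu(\bar y_\tau)\equiv\mu(\bar x)\pmod2,\qquad
|\A_{G_\tau}(\bar y_\tau)-(a-s+\tau)|\le2\eps .
\]
Since $\det(I-LP^k)<0<\det(I-L)$, formula (\ref{parity}) shows that the orbit underlying $\bar y_\tau$ is not $x$. Its action therefore belongs to ${\cal S}$.

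It follows that $[a-s,a-s+\tau_0]$ is covered by at most $\nu$ intervals of length $4\eps$. This contradicts the choice of $c_0$. Hence $\gamma(\phi^k)\ge\eps/2$ for all large $k$. No iterate of $\phi$ is the identity, so the remaining values of $k$ are covered by decreasing the constant. $\square$

\section{Hamiltonian systems with finitely many periodic orbits}

We first complete the proof of Theorem \ref{main1}. Near an elliptic orbit, the iterates are under polynomial control on a ball of polynomial size. This allows a local version of the displacement argument of \cite{JS}. It rests on the energy-capacity inequality (see \cite{Us,JS}): if $\psi$ displaces a symplectically embedded ball of radius $r$ from itself, then $\gamma(\psi)\ge\pi r^2$.

\begin{lemma}\label{jets}
Let $\phi$ be a germ of diffeomorphism of $\R^{2n}$ fixing $0$, and suppose that all eigenvalues of $P=D\phi(0)$ have modulus one.
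\begin{enumerate}
\item For every $r$ there is $b>0$ such that, for large $k$, the map $\phi^k$ is defined on $\{|z|\le k^{-b}\}$, takes values in a fixed small ball, and has all derivatives of order at most $r+1$ bounded by $k^b$ there.
\item Either $P$ is diagonalizable over $\C$ and $\phi$ is formally conjugate to $P$, or there is $r$ such that the norm of the $r$-jet of $\phi^k$ at $0$ tends to infinity with $k$.
\end{enumerate}
\end{lemma}

\paragraph{Proof:} Put $R_k=\max_{0\le j\le k}\|P^j\|\le Ck^{2n}$ and $\sigma=c/(kR_k)$, with $c$ small. While an orbit stays in $\{|z|\le\sigma\}$, the derivative of $\phi$ along it is $P+O(\sigma)$. By variation of constants, any product of at most $k$ such matrices has norm at most $2R_k$. Induction on $j\le k$ now shows that $\phi^j$ maps $\{|z|\le\sigma/(2R_k)\}$ into $\{|z|\le\sigma\}$, with $\|D\phi^j\|\le2R_k$.

For $l\ge2$, the chain rule gives
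\[
D^l\phi^{j+1}=D\phi(\phi^j)\,D^l\phi^j+W_{l,j},
\]
where $W_{l,j}$ is a polynomial, with bounded coefficients and degree at most $l$, in the derivatives of $\phi^j$ of order less than $l$. Variation of constants and induction on $l$ give polynomial bounds in $k$. This proves the first assertion.

The $r$-jet of $\phi$ acts linearly, by composition, on polynomials modulo terms of degree greater than $r$. The eigenvalues of this operator are products of eigenvalues of $P$, so they have modulus one. Its powers are therefore either bounded or tend to infinity. Their matrix entries are polynomials in the coefficients of the $r$-jet of $\phi^k$ and include those coefficients. So the same alternative holds for the jets.

Suppose that the jets are bounded for every $r$. Then $P$ is diagonalizable over $\C$, and a subsequence of the formal series
\[
h_k=\frac1k\sum_{j=0}^{k-1}P^{-j}\circ\phi^j
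\]
converges coefficientwise to a series $h$ with linear part $I$. Since
\[
P^{-1}\circ h_k\circ\phi-h_k=\frac1k\big(P^{-k}\circ\phi^k-{\rm id}\big)\longrightarrow0,
\]
we have $h\circ\phi=P\circ h$. $\square$

\paragraph{Proof of Theorem \ref{main1}, Part (2):}
As before, we may assume that $x$ is fixed, and we work in a Darboux chart centred at $x$. A symplectic matrix that is diagonalizable over $\C$ with unit eigenvalues is conjugate to a sum of planar rotations. Since $x$ is not formally a rotation, the second alternative of Lemma \ref{jets} holds for some $r$. Let $b$ correspond to this $r$.

For large $k$, the Taylor polynomial of degree $r$ of $\phi^k-{\rm id}$ has a coefficient of modulus at least one. Put $\rho=k^{-b-1}$. By equivalence of norms on polynomials, its maximum on $\{|z|\le\rho\}$ is at least $c\rho^r$. The Taylor remainder there is at most $Ck^b\rho^{r+1}=C\rho^r/k$. Hence there is a point $z$ with $|z|\le\rho$ and
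\[
|\phi^k(z)-z|\ge\delta:=\tfrac12c\rho^r .
\]
The map $\phi^k$ is $k^b$-Lipschitz on the ball of radius $\delta/(4k^b)$ about $z$, so it displaces that ball. The energy-capacity inequality gives
\[
\gamma(\phi^k)\ge c\,k^{-2r(b+1)-2b}
\]
for large $k$. Again no iterate of $\phi$ is the identity, and the result follows. $\square$

\subsection{Liouville rotation vectors}

Let $\phi$ satisfy $(B_1)$, and let $\psi=\phi^q$ be as in the introduction. We need the following known facts. Let $F$ be a Hamiltonian on $\CP^n$ whose time-one map has finitely many fixed points.
\begin{description}
\item[(a)] The min-max values $c_j(F)$, $j\in\Z$, of the homogeneous generators of quantum homology are non-decreasing in $j$. They satisfy
\[
c_{j+n+1}(F)=c_j(F)+1,\qquad c([M],F)+c([M],\bar F)=c_n(F)-c_0(F).
\]
Each is the action of a capped orbit with non-zero local Floer homology \cite{EP,GG3}.
\item[(b)] Composing the flow with the loop that rotates one homogeneous coordinate shifts the index $j$ by one and adds a common constant to the $c_j$ \cite{Se,EP}.
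\item[(c)] The dimension of the local Floer homology of an isolated fixed point is the same for the $k$-th iterate, provided no multiplier other than $1$ is a $k$-th root of unity \cite{GG1}.
\item[(d)] If the time-one map has finitely many periodic points, then the dimensions of the local Floer homologies of its fixed points add up to $n+1$ \cite{Sh}.
\end{description}
The following is a version of the $\gamma$-norm convergence theorem of \cite{GG3} that does not assume the number of periodic points to be minimal.

\begin{proposition}\label{recurrence}
If $\|k\theta\|<1/(n+1)$, then $\gamma(\psi^k)\le\|k\theta\|$.
\end{proposition}

\paragraph{Proof:} Let $F$ be the $k$-th iterate of a Hamiltonian generating $\psi$, and put $\delta=\|k\theta\|$. By (c) and the choice of $q$, the fixed points of $\psi^k$ with non-zero local homology are the essential points of $\psi$. By (a), each difference $c_{j+1}(F)-c_j(F)$ is therefore within $\delta$ of an integer.

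These differences are non-negative, and any $n+1$ consecutive ones add up to $1$. As $(n+1)\delta<1$, one of them is at least $1-\delta$. The next $n$ differences add up to at most $\delta$. Thus $c_{j+n}(F)-c_j(F)\le\delta$ for some $j$. By (b), there is a Hamiltonian $F'$ generating $\psi^k$ with $c_n(F')-c_0(F')\le\delta$. $\square$

\paragraph{Proof of Theorem \ref{main2}, Part (1):}
By $(B_2)$ and Proposition \ref{recurrence},
\[
\liminf_{k\to\infty}k^N\gamma(\phi^{qk})=0\quad\hbox{for every }N.
\]
All orbits in $\CP^n$ are contractible. Part (1) of Theorem \ref{main1} shows that every periodic point is elliptic, and part (2) then shows that it is formally a rotation. $\square$

\paragraph{Proof of Part (2):}
Let $x$ be a fixed point of $\psi$, and use an analytic chart centred at $x$. Since $x$ is an isolated fixed point, the \L ojasiewicz inequality gives an integer $l\ge1$ such that
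\begin{equation}\label{loj}
|\psi(z)-z|\ge c|z|^l\quad\hbox{near }0 .
\end{equation}
Suppose that $P=D\psi(x)$ fixes a vector $v\ne0$. By part (1), there is a polynomial map $h$ with $h(0)=0$, $Dh(0)=I$ and
\[
\psi(h(z))=h(Pz)+O(|z|^{l+1}).
\]
The curve $z(t)=h(tv)$ satisfies $|z(t)|\ge c|t|$ and $|\psi(z(t))-z(t)|=O(|t|^{l+1})$. This contradicts (\ref{loj}).

Hence all fixed points of $\psi$ are non-degenerate. By the choice of $q$, none of their multipliers is a root of unity. Each has one-dimensional local Floer homology, so by (d) there are exactly $n+1$ of them. Finally, $\phi$ has at least $n+1$ fixed points by Fortune's theorem \cite{Fo}, so all its periodic points are fixed. $\square$

\begin{remark}\rm
Analyticity was used only for (\ref{loj}). Part (2) therefore holds for every $C^\infty$ map such that $\psi$ satisfies (\ref{loj}), with some $l$, at each fixed point.
\end{remark}

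\subsection{Applications}

Theorem \ref{main1} and Proposition \ref{recurrence} also give the following alternative, with no arithmetic hypothesis.

\begin{corollary}
Let $\phi$ be a Hamiltonian diffeomorphism of $\CP^n$ with a periodic point that has exactly $2m<2n$ multipliers on the unit circle. Then either $\phi$ has infinitely many periodic points, or there is $c>0$ such that
\[
\|k\theta\|\ge c\,k^{-16m^2}\quad\hbox{for all }k\ge1 .
\]
\end{corollary}

For $m=0$, the second alternative is excluded by Dirichlet's theorem. This recovers, for $\CP^n$, the theorem of \cite{GG2} that a hyperbolic periodic point forces infinitely many periodic points.

We finish with systems of the type considered in \cite{GM}. Let $H(t,u)$ be $1$-periodic in $t$ and smooth for $u\in\C^{n+1}\setminus\{0\}$, with $H(t,\zeta u)=|\zeta|^2H(t,u)$ for all $\zeta\in\C$. Let $J$ be multiplication by $i$. Consider the non-zero solutions of
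\begin{equation}\label{twisted}
\left\{\begin{array}{l}
-J\dot u(t)=\nabla H(t,u(t)),\\
u(k)=e^{2\pi i\alpha}u(0)\quad\hbox{for some integer $k\ge1$ and some $\alpha\in\R$.}
\end{array}\right.
\end{equation}
The values $\alpha=0$, $1/2$ and $\pm1/4$ give periodic, anti-periodic and skew-periodic solutions. Adding a large multiple of $|u|^2$ makes $H$ convex and only rotates the phases of the solutions.

\begin{corollary}
Suppose that (\ref{twisted}) has only finitely many solutions $u_1,\dots,u_r$ up to complex multiples. Choose $q$ such that $u_j(q)=e^{2\pi i\alpha_j}u_j(0)$ for all $j$, and assume that $(\alpha_1,\dots,\alpha_r)$ is Liouville. Then each $u_j$ is linearly stable, that is, all solutions of the system linearized along $u_j$ are bounded. If $H$ is real analytic on $\R\times(\C^{n+1}\setminus\{0\})$, then $r=n+1$.
\end{corollary}

\paragraph{Proof:} The flow preserves $|u|$ and commutes with complex scalars. It thus induces a Hamiltonian flow on $\CP^n$, and the periodic points of its time-one map are the lines $\C u_j(0)$. Modulo $\Z$, their actions for the $q$-th iterate agree with the $\alpha_j$ up to a common sign and a common constant \cite{Th}. Replacing $q$ by a multiple preserves the Liouville property, so Theorem \ref{main2} applies. This gives the count in the analytic case.

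After multiplication by $e^{-2\pi i\alpha_j}$, the linearized time-$q$ map at $u_j(0)$ is the identity on $\C u_j(0)$. It preserves the symplectic complement of this line, on which it is the linearization of the induced map of $\CP^n$. Its powers are therefore bounded by part (1) of Theorem \ref{main2}. $\square$

\begin{thebibliography}{99}

\bibitem{Br} B. Bramham, {\it Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid}, Invent. Math. 199 (2015).

\bibitem{CGG1} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, {\it Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective}, Math. Z. 308 (2024).

\bibitem{CGG2} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, {\it On the generic behavior of the spectral norm}, Pacific J. Math. 328 (2024).

\bibitem{CGG3} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel, {\it On the Hofer--Zehnder conjecture for Reeb flows without symmetry}, arXiv:2611.17542.

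\bibitem{EP} M. Entov, L. Polterovich, {\it Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003).

\bibitem{Fo} B. Fortune, {\it A symplectic fixed point theorem for $\CP^n$}, Invent. Math. 81 (1985).

\bibitem{GM} N. Ghoussoub, A. Moameni, {\it Selfdual variational principles for periodic solutions of Hamiltonian and other dynamical systems}, Comm. Partial Differential Equations 32 (2007).

\bibitem{Gi} V. L. Ginzburg, {\it The Conley conjecture}, Ann. of Math. 172 (2010).

\bibitem{GG1} V. L. Ginzburg, B. Z. G\"urel, {\it Local Floer homology and the action gap}, J. Symplectic Geom. 8 (2010).

\bibitem{GG2} V. L. Ginzburg, B. Z. G\"urel, {\it Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms}, Duke Math. J. 163 (2014).

\bibitem{GG3} V. L. Ginzburg, B. Z. G\"urel, {\it Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. 214 (2018).

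\bibitem{GG4} V. L. Ginzburg, B. Z. G\"urel, {\it Pseudo-rotations vs. rotations}, arXiv:1812.05782.

\bibitem{JS} D. Joksimovi\'c, S. Seyfaddini, {\it A H\"older-type inequality between the $C^0$ distance and Viterbo's spectral metric}, Int. Math. Res. Not. (2024).

\bibitem{KS} A. Kislev, E. Shelukhin, {\it Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).

\bibitem{LZ} Y. Long, C. Zhu, {\it Closed characteristics on compact convex hypersurfaces in $\R^{2n}$}, Ann. of Math. 155 (2002).

\bibitem{Sa} D. Salamon, {\it Lectures on Floer homology}, IAS/Park City Math. Ser. 7, Amer. Math. Soc. (1999).

\bibitem{Se} P. Seidel, {\it $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{Sh} E. Shelukhin, {\it On the Hofer--Zehnder conjecture}, Ann. of Math. 195 (2022).

\bibitem{Th} D. Th\'eret, {\it Rotation numbers of Hamiltonian isotopies in complex projective spaces}, Duke Math. J. 94 (1998).

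\bibitem{Us} M. Usher, {\it The sharp energy-capacity inequality}, Commun. Contemp. Math. 12 (2010).

\end{thebibliography}

\end{document}
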